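\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\half}{\frac{1}{2}}
\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\intt}{\int_{-\infty}^{\infty}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\bl}{\boldsymbol{\ell}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Large values of character sums]{Large values of character sums longer than the square root of a prime modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove a large value estimate for character sums with arbitrary bounded coefficients to a prime modulus. It saves a power over the mean value theorem for every $\half<\sigma<1$, in a range of lengths depending on $\sigma$. This gives a new zero density estimate for the twists of a cusp form.
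\end{abstract}
\maketitle

\section{Introduction}

The orthogonality of Dirichlet characters limits how often a character sum can be large. Let $q$ be a prime, write $n\sim N$ for $N<n\le 2N$, and consider
\begin{align}
\label{adef} A(\chi)=\sum_{n\sim N} a_n\chi(n), \qquad |a_n|\le 1.
\end{align}
For $\half<\sigma<1$, let $R$ be the number of $\chi \bmod q$ with $|A(\chi)|\ge N^\sigma$. The mean value theorem
\begin{align}
\label{mvt} \sum_{\chi \bmod q}\Big|\sum_{n\le X} c_n\chi(n)\Big|^2\le (q+X)\sum_{n\le X}|c_n|^2,
\end{align}
applied to $A(\chi)$ and to $A(\chi)^2$, shows for $q^\half\le N\le q$ that
\begin{align}
\label{classical} R\ll q^\epsilon\min\big(qN^{1-2\sigma},\, N^{4-4\sigma}\big).
\end{align}
The analogue of Montgomery's large value conjecture predicts $R\ll q^\epsilon N^{2-2\sigma}$. For $\sigma>\frac34$, the method of Hal\'asz and Montgomery \cite{mon}, developed by Huxley \cite{hux} and Jutila \cite{jut}, improves on \eqref{classical}. Guth and Maynard \cite{gutmay} passed the point $\sigma=\frac34$ for Dirichlet polynomials in the $t$-aspect, and Chen \cite{che} carried their method over to characters. Chen's bound contains the term $qN^{\frac{12}{5}-4\sigma}$, so it can improve on \eqref{classical} only if $\sigma>\frac{7}{10}$. For $\half<\sigma\le\frac{7}{10}$ we know of no earlier power saving over \eqref{classical}, at any length.

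In this paper we obtain such a saving for every $\half<\sigma<1$. The second bound in \eqref{classical} comes from the estimate $\sum_\chi |A(\chi)|^4\ll N^{4+\epsilon}$, which cannot be improved, since one character can contribute $N^4$. We show that once $N>q^{\half+\epsilon}$, this estimate can be nearly attained only through very large values of $A(\chi)$.

\begin{theorem}\label{main}
Let $q$ be a prime, let $N\ge q^\half$, and let $A(\chi)$ be as in \eqref{adef}. For any $\epsilon>0$ we have
\begin{align}
\label{thmline} \sum_{\substack{\chi \bmod q\\ |A(\chi)|\le N^{16/17}}} |A(\chi)|^4\ll_\epsilon N^{4+\epsilon}\Big(\frac{q}{N^2}\Big)^{\frac{1}{50}}.
\end{align}
The remaining characters satisfy
\begin{align}
\label{top} \sum_{\substack{\chi \bmod q\\ |A(\chi)|> N^{16/17}}} |A(\chi)|^2\ll N^2.
\end{align}
In particular,
\begin{align}
\label{lv} R\ll_\epsilon N^{2-2\sigma}+N^{4-4\sigma+\epsilon}\Big(\frac{q}{N^2}\Big)^{\frac{1}{50}}.
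\end{align}
\end{theorem}
\noindent The new part is \eqref{thmline}; the bound \eqref{top} is a standard consequence of Burgess's estimate. For fixed $\sigma$ and $\delta>0$, \eqref{lv} saves a power of $q$ over \eqref{classical} throughout
\[
q^{\half+\delta}\le N\le q^{\frac{1}{3-2\sigma}}.
\]

At the upper end of this range the two bounds in \eqref{classical} agree, and this is the critical length in the zero density problem for $L$-functions of degree two. Let $\mathfrak f$ be a holomorphic cuspidal newform. Write $\mathcal N(\sigma,T,\mathfrak f\otimes\chi)$ for the number of zeros $\beta+i\gamma$ of $L(s,\mathfrak f\otimes\chi)$ with $\beta\ge\sigma$ and $|\gamma|\le T$, the critical line being $\Re(s)=\half$. Kamiya \cite{kam} proved a density estimate for such twists with the exponent $\frac{4(1-\sigma)}{3-2\sigma}$, which Ivi\'c \cite{ivi} had obtained in the $t$-aspect. We lower this exponent in the $q$-aspect.

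\begin{theorem}\label{density}
Fix a holomorphic cuspidal newform $\mathfrak f$, a number $T\ge1$, and $\half<\sigma\le\frac34$. For primes $q$ not dividing the level of $\mathfrak f$, we have
\[
\sum_{\substack{\chi \bmod q\\ \chi\ne\chi_0}}\mathcal N(\sigma,T,\mathfrak f\otimes\chi)\ll_{\mathfrak f,T,\sigma,\epsilon} q^{\kappa+\epsilon},\qquad
\kappa=\frac{4(1-\sigma)}{3-2\sigma}-\frac{(2\sigma-1)^2}{(3-2\sigma)(148-100\sigma)}.
\]
\end{theorem}
\noindent Here and below $\chi_0$ is the principal character. The interest lies mainly in $\sigma\le\frac7{10}$, where the methods mentioned above give no improvement.

Theorem \ref{main} can also be read as a bound for bilinear forms. In the P\'olya--Vinogradov range $N>q^{\half+\epsilon}$, a bilinear form with kernel $K(mn)$ is usually estimated by completion. That requires cancellation in correlation sums of $K$ twisted by additive characters, which is available for trace functions \cite{fkm}. We find that the multiplicative Fourier coefficients
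\begin{align}
\label{fourier} \widehat K(\chi)=\frac1{q-1}\sum_{x\in\F_q^\times}K(x)\overline\chi(x)
\end{align}
already suffice.

\begin{corollary}\label{bilinear}
Let $q$ be a prime and $N\ge q^\half$. Let $K:\F_q\to\mathbb C$ be any function with $K(0)=0$ and $\sum_x|K(x)|^2\le q-1$. For $|a_m|,|b_n|\le1$ we have
\[
\sum_{m,n\sim N}a_mb_nK(mn)\ll_\epsilon N^2\max_\chi|\widehat K(\chi)|+N^{2+\epsilon}\Big(\frac q{N^2}\Big)^{\frac1{100}}.
\]
\end{corollary}
\noindent There can be no such saving for $N<\half q^\half$. Indeed, let $a_n$, $b_n$ and $K(n)$, for $1\le n<q$, all equal the same random completely multiplicative function with values $\pm1$. Every term of the bilinear form is then $1$, while high moments show that $\max|\widehat K(\chi)|\ll q^{-\half+\epsilon}$ with probability close to $1$.

Our last application concerns products of small primes.

\begin{corollary}\label{primes}
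Fix $\delta>0$. Let $q$ be a large prime, let $q^{\half+\delta}\le N<\half q$, and let $\mathcal P$ be the set of primes $p\sim N$. Suppose that
\begin{align}
\label{hyp} \Big|\sum_{p\in\mathcal P}\chi(p)\Big|\le \frac{N}{(\log N)^3}\quad\text{for all }\chi\ne\chi_0 \bmod q.
\end{align}
Then every $a\in\F_q^\times$ has $(1+o(1))|\mathcal P|^4/q$ representations as $p_1p_2p_3p_4$ with $p_i\in\mathcal P$, and all but $o(q)$ classes have $(1+o(1))|\mathcal P|^2/q$ representations as $p_1p_2$. For given $N$, the condition \eqref{hyp} fails for at most $O((\log N)^{20})$ primes $q\le N^2$.
\end{corollary}
\noindent The usual argument, based on a zero density estimate $q^{c(1-\sigma)}$ for Dirichlet $L$-functions, needs $N>q^{\frac c4}$. Thus the range in Corollary \ref{primes} is the one that the density hypothesis $c=2$ would give.

We have kept to prime moduli, where every non-principal character is primitive and the auxiliary variables in the proof are automatically invertible. The exponents $\frac1{50}$ and $\frac{16}{17}$ were chosen to keep the arithmetic simple. Our estimate remains far from Montgomery's conjecture. It also does not improve the density estimates for Dirichlet $L$-functions themselves, whose critical length lies below $q^\half$.

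The proof begins with the amplification and divisor switching of Duke, Friedlander and Iwaniec \cite{dfi}, which were devised for Kloosterman fractions and refined by Bettin and Chandee \cite{betcha}. Like Pascadi \cite{pas}, we amplify with residue classes in place of characters. In those papers the kernel is an explicit exponential, and one arrives at Kloosterman sums. Our kernel is an unknown function, so the later steps are different. Averages over affine maps of small height, which arise in Section \ref{jacobi}, also play a central part in \cite{gutmay}. The use of a high moment to show that a very short sum is rarely large is familiar from the work of Matom\"aki and Radziwi\l\l\ \cite{matrad}.

\section{Sketch}

Put $H=N^2/q$, so that a typical $x\in\F_q^\times$ has about $H$ representations as $m/n$ with $m,n\sim N$. If the left hand side of \eqref{thmline} were nearly $N^4$, there would be a bounded function $f$ on $\F_q^\times$, with all $\widehat f(\chi)$ small, for which
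\[
\sum_{m,n\sim N}a_m\overline{a_n}f\Big(\frac mn\Big)
\]
is nearly $N^2$. We apply the Cauchy--Schwarz inequality in $n$ and amplify with primes $\ell_1,\ell_2$ a little smaller than $H^\half$. This leads to a sum over the solutions of $\ell_1m_1-\ell_2m_2=dn$ of
\[
f\Big(\frac{m_1}n\Big)\overline f\Big(\frac{m_2}n\Big)=f\Big(\frac{dx}{\ell_1x-\ell_2}\Big)\overline f\Big(\frac{d}{\ell_1x-\ell_2}\Big),\qquad x=\frac{m_1}{m_2}\in\F_q^\times.
\]
The summand depends on $m_1$ and $m_2$ only through $x$. The condition $d\mid \ell_1m_1-\ell_2m_2$, on the other hand, varies among the $H$ representations of $x$. Apart from the effect of small divisors of $d$, it may therefore be replaced by its density $1/d$, without any knowledge of $f$. This is the main point of the proof.

Now $d$ runs freely over an interval. Another application of Cauchy--Schwarz shows that for many $d,d'$, the function $g(y)=f(dy)\overline f(d'y)$ correlates with its images under the maps $y\mapsto(\ell_2y+1)/\ell_1$. By the bound for Jacobi sums, $g$ must have a large mean value. So $f$ correlates with many of its dilates by small fractions $d/d'$. This forces $\widehat f$ to concentrate on a translate of the set where $\sum_d\chi(d)$ is large. That set is small, which is incompatible with every $\widehat f(\chi)$ being small.

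\section{Proof of Theorem \ref{main}}

\subsection{The largest values}
Let $\mathcal B$ be the set of $\chi$ with $|A(\chi)|>N^{16/17}$, and let $\Sigma$ be the left hand side of \eqref{top}, so that $|\mathcal B|\le \Sigma N^{-32/17}$. Burgess's bound \cite[Theorem 12.6]{iwakow} gives
\[
\sum_{n\sim N}\chi(n)\ll N^\half q^{\frac3{16}}\log q\ll N^{\frac78}\log N
\]
for $\chi\ne\chi_0$. Since $\Sigma=\sum_{n}a_n\sum_{\chi\in\mathcal B}\overline{A(\chi)}\chi(n)$, the Cauchy--Schwarz inequality yields
\[
\Sigma^2\ll N\sum_{\chi,\psi\in\mathcal B}|A(\chi)A(\psi)|\Big|\sum_{n\sim N}\chi\overline\psi(n)\Big|\ll N\Sigma\big(N+|\mathcal B|N^{\frac78}\log N\big).
\]
Thus $\Sigma\ll N^2+\Sigma N^{-\frac1{136}}\log N$. This proves \eqref{top} for large $N$, and for bounded $N$ it is trivial. As \eqref{lv} follows from \eqref{thmline} and \eqref{top}, it remains to prove \eqref{thmline}.

\subsection{Set up}
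Define
\[
H=\frac{N^2}q,\qquad M=\frac1{N^4}\sum_{\chi\notin\mathcal B}|A(\chi)|^4.
\]
We must show that $M\ll N^\epsilon H^{-1/50}$. If $N>q/10$, then \eqref{mvt} gives $M\ll N^{-2/17}\le H^{-1/17}$, which is enough. So let $N\le q/10$. By \eqref{mvt} and the divisor bound we have $M\ll q^\epsilon$. Hence we may also assume that $q$ is large and that $H\ge q^{\epsilon_0}$, where $\epsilon_0>0$ is fixed and arbitrarily small. From now on $\epsilon$ denotes an arbitrarily small positive number which may change from line to line, and implied constants may depend on $\epsilon$ and $\epsilon_0$. Set
\begin{align}
\label{params} \Delta=H^{\frac1{50}},\qquad L=\Delta^{23},\qquad D=\Delta^{21},\qquad E=\Delta^4.
\end{align}
Note that $\Delta^{50}=H\le N\le q$, and in particular $L\le q^\half$. Our goal is $M\ll q^\epsilon\Delta^{-1}$.

We write $e(u)=e^{2\pi iu}$. Fractions in the argument of a function on $\F_q$ are computed in $\F_q$. All characters, including $\chi_0$, vanish at $0$. If $g$ is a function on $\F_q$ with $g(0)=0$, then in the notation \eqref{fourier} we have
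\[
g=\sum_\chi\widehat g(\chi)\chi,\qquad \|g\|_2^2:=\frac1{q-1}\sum_x|g(x)|^2=\sum_\chi|\widehat g(\chi)|^2.
\]
For $r\in\F_q^\times$ we put
\begin{align}
\label{corr} C_g(r)=\frac1{q-1}\sum_xg(rx)\overline{g(x)}=\sum_\chi|\widehat g(\chi)|^2\chi(r).
\end{align}

\subsection{Short character sums}
Let $\Delta\le U\le q$ and $P(\chi)=\sum_{u\sim U}c_u\chi(u)$ with $|c_u|\le 1/U$. We claim that for fixed $v>0$,
\begin{align}
\label{short} \sum_{\substack{\chi \bmod q\\ |P(\chi)|>U^{-v}}}|P(\chi)|^2\ll q^{2v+\epsilon}.
\end{align}
Choose the integer $k\ge1$ with $U^{k-1}<q\le U^k$. It is bounded in terms of $\epsilon_0$. The sum $P(\chi)^k$ has length at most $(2U)^k$ and coefficients $O(q^\epsilon U^{-k})$, so \eqref{mvt} gives $\sum_\chi|P(\chi)|^{2k}\ll q^\epsilon$. The left hand side of \eqref{short} is therefore $O(q^\epsilon U^{2v(k-1)})$, which proves the claim.

\subsection{Poisson summation}
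For $x\in\F_q$ let
\[
\Lambda_x=\{\m=(m_1,m_2)\in\Z^2: m_1\equiv xm_2 \bmod q\}.
\]
Fix a Schwartz function $\Phi\ge0$ on $\R^2$ with $\Phi\ge1$ on $[1,2]^2$, whose Fourier transform $\widehat\Phi$ is supported in $[-1,1]^2$. For $\xi\in\R^2$, let $\|\xi\|$ be the distance from $\xi$ to $\Z^2$ in the supremum norm, and put
\[
W(\xi)=\sum_{\mathbf k\in\Z^2}\widehat\Phi(N(\mathbf k-\xi)).
\]
Then $W(\xi)\ll1$, and $W(\xi)=0$ unless $\|\xi\|\le1/N$. Detecting the congruence with additive characters and applying Poisson summation, we get
\begin{align}
\label{poisson} \sum_{\m\in\Lambda_x}\Phi\Big(\frac\m N\Big)e(\xi\cdot\m)=H\sum_{b \bmod q}W\Big(\xi+\frac bq(1,-x)\Big)=HW(\xi)+O(H\nu(x,\xi)),
\end{align}
where $\nu(x,\xi)$ is the number of $b\in\F_q^\times$ with $\|\xi+\frac bq(1,-x)\|\le1/N$. The map $(b,x)\mapsto(b,-bx)$ is injective on $\F_q^\times\times\F_q$, so
\[
\sum_x\nu(x,\xi)\ll \Big(\frac qN+1\Big)^2\ll \frac qH.
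\]
It follows that for any function $\Psi$ on $\F_q$, and uniformly in $\xi$,
\begin{align}
\label{equi} \sum_{x\in\F_q}\Psi(x)\sum_{\m\in\Lambda_x}\Phi\Big(\frac\m N\Big)e(\xi\cdot\m)=HW(\xi)\sum_{x\in\F_q}\Psi(x)+O\big(q\max_x|\Psi(x)|\big).
\end{align}

We will also need the mean square of $\nu(x):=\nu(x,0)$. For $x\ne0$, this counts pairs of integers with $0<|b_1|,|b_2|\le q/N$ and $b_2\equiv-xb_1 \bmod q$. Two pairs belonging to the same $x$ satisfy $b_1b_2'\equiv b_2b_1' \bmod q$. Since $(q/N)^2\le q$, a choice of $b_1,b_2'$ leaves $O(1)$ values for the non-zero integer $b_2b_1'$. By the divisor bound,
\begin{align}
\label{nu2} \sum_{x\ne0}\nu(x)^2\ll q^\epsilon\Big(\frac qN\Big)^2=\frac{q^{1+\epsilon}}H.
\end{align}

\subsection{Passing to a bounded kernel}
Define
\[
h(x)=\frac1{N^2}\sum_{\chi\notin\mathcal B}|A(\chi)|^2\chi(x).
\]
Then
\begin{align}
\label{hprops} \sum_{m,n\sim N}a_m\overline{a_n}h\Big(\frac mn\Big)=N^2M,\qquad\|h\|_2^2=M,\qquad\max_\chi|\widehat h(\chi)|\le N^{-\frac2{17}}.
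\end{align}
For $x\ne0$ let $\varrho(x)$ be the number of $\m\in\Lambda_x$ with $m_1,m_2\sim N$. By \eqref{poisson} we have $\varrho(x)\ll H(1+\nu(x))$. If the sum defining $h(x)$ were extended to all characters, it would be at most $\varrho(x)/H$ in absolute value, by orthogonality. The added characters contribute $O(1)$, by \eqref{top}. Hence
\[
h(x)\ll1+\nu(x).
\]
Let $f(x)=h(x)$ if $x\ne0$ and $\nu(x)=0$, and let $f(x)=0$ otherwise. Using \eqref{nu2}, we obtain
\begin{align}
\label{fprops} f(x)\ll1,\qquad\|f-h\|_2\ll q^\epsilon H^{-\half},
\end{align}
and also $\sum_{x\neq 0}\varrho(x)|f(x)-h(x)|\ll q^{1+\epsilon}$. Therefore
\begin{align}
\label{mtob} M=\frac B{N^2}+O\Big(\frac{q^\epsilon}H\Big),\qquad\text{where}\quad B=\sum_{m,n\sim N}a_m\overline{a_n}f\Big(\frac mn\Big).
\end{align}
In the next four subsections we use only that $f$ is bounded and $f(0)=0$, and we prove
\begin{align}
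\label{goal} B\ll q^\epsilon N^2\big(\Delta^{-1}+\mathcal Q(f)^{\frac14}\big),\qquad\text{where}\quad\mathcal Q(f)=\sum_{\Delta^{17}<d,d'\le8L}\frac{|C_f(d/d')|^2}{dd'}.
\end{align}

\subsection{Amplification}
Let $\mathcal L$ be the set of primes $\ell\sim L$, so that $|\mathcal L|\gg L/\log L$. Fix a smooth function $0\le w\le1$, supported in $[\half,3]$ and equal to $1$ on $[1,2]$. For each integer $n\in[\half N,3N]$ we have $0<n<q$ and
\[
|\mathcal L|\sum_{m\sim N}a_mf\Big(\frac mn\Big)=\sum_{r \bmod n}\ \sum_{\substack{\ell\in\mathcal L,\ m\sim N\\ \ell m\equiv r \bmod n}}a_mf\Big(\frac mn\Big).
\]
Applying Cauchy--Schwarz first in $n$ and then in $r$, we get
\begin{align}
\label{btos} |B|^2\ll q^\epsilon\frac{N^2}{L^2}S,
\end{align}
where
\[
S=\sum_nw\Big(\frac nN\Big)\sum_{\substack{\ell_1,\ell_2\in\mathcal L,\ m_1,m_2\sim N\\ \ell_1m_1\equiv\ell_2m_2 \bmod n}}a_{m_1}\overline{a_{m_2}}f\Big(\frac{m_1}n\Big)\overline f\Big(\frac{m_2}n\Big).
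\]
Throughout, $k$ will now stand for $\ell_1m_1-\ell_2m_2$. Write $k=dn$, so that $|d|\le8L$.

Two kinds of terms are estimated trivially. If $|d|\le D$, we choose $d,n,\ell_2,m_2$ in $O(DLN^2)$ ways, and these determine $\ell_1m_1$. If $\ell_1=\ell_2$ and $d\ne0$, we choose $\ell_1,m_1,m_2$ in $O(LN^2)$ ways, and then $n$ divides the non-zero integer $k$. By the divisor bound, all these terms contribute $O(q^\epsilon L^2N^2\Delta^{-2})$. Interchanging the indices $1$ and $2$ conjugates a term and changes the sign of $d$. Thus
\begin{align}
\label{stos1} S\ll|S_1|+q^\epsilon L^2N^2\Delta^{-2},
\end{align}
where $S_1$ is the part of $S$ with $\ell_1\ne\ell_2$ and $D<d\le8L$.

We now eliminate $n$ in favour of $d$, which is invertible modulo $q$. For $\bl=(\ell_1,\ell_2)\in\mathcal L^2$ and $x\in\F_q$, define
\[
F_{\bl,d}(x)=f\Big(\frac{dx}{\ell_1x-\ell_2}\Big)\overline f\Big(\frac d{\ell_1x-\ell_2}\Big)
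\]
if $\ell_1x\ne\ell_2$, and $F_{\bl,d}(x)=0$ otherwise. When $k=dn$ we have $f(m_1/n)\overline f(m_2/n)=F_{\bl,d}(m_1/m_2)$. We detect the condition $d\mid k$ with additive characters, and find
\[
|S_1|\le\sum_{m_1,m_2\sim N}\Big|\sum_{\ell_1\ne\ell_2}\ \sum_{D<d\le8L}\frac1d\sum_{j \bmod d}e\Big(\frac{jk}d\Big)w\Big(\frac k{dN}\Big)F_{\bl,d}\Big(\frac{m_1}{m_2}\Big)\Big|.
\]
Let $s$ be the denominator of $j/d$ in lowest terms. Then $|S_1|\le S_2+S_3$, where $S_2$ and $S_3$ are the same expression with the inner sum restricted to $s>E$ and to $s\le E$ respectively.

\subsection{Removing the divisibility condition (large denominators)}
We insert $w(u)=\intt\widehat w(\theta)e(\theta u)\,d\theta$ and apply Cauchy--Schwarz in $m_1,m_2$. Since $\Phi$ is a non-negative majorant, this gives
\begin{align}
\label{s2t} S_2\ll N\intt|\widehat w(\theta)|\,T(\theta)^\half\,d\theta,
\end{align}
where
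\[
T(\theta)=\sum_{x\in\F_q}\sum_{\m\in\Lambda_x}\Phi\Big(\frac\m N\Big)\Big|\sum_{\bl,d,j}\frac{F_{\bl,d}(x)}de(\xi\cdot\m)\Big|^2,\qquad\xi=\Big(\frac jd+\frac\theta{dN}\Big)(\ell_1,-\ell_2).
\]
Here $\bl,d,j$ run over the same ranges as in $S_2$, so that $\sum_{\bl,d,j}1/d\ll L^3$. Opening the square and applying \eqref{equi} with $\Psi=F_{\bl,d}\overline{F_{\bl',d'}}$, we get
\begin{align}
\label{tbound} T(\theta)\ll N^2\sum_{\substack{\bl,d,j,\ \bl',d',j'\\ \|\xi-\xi'\|\le1/N}}\frac1{dd'}+qL^6.
\end{align}
In particular $T(\theta)\ll N^2L^6$ for all $\theta$. By the rapid decay of $\widehat w$, the range $|\theta|>\Delta$ contributes $O(N^2)$ to \eqref{s2t}.

Suppose that $|\theta|\le\Delta$ and $\|\xi-\xi'\|\le1/N$. Since $L/D=\Delta^2$ and $N\ge\Delta^{50}$, we have
\[
\Big\|\frac jd(\ell_1,-\ell_2)-\frac{j'}{d'}(\ell_1',-\ell_2')\Big\|\ll\frac{\Delta^3}N\le\Delta^{-47}.
\]
If the left hand side were non-zero, it would be at least $1/(dd')\ge\Delta^{-46}/64$. As $\Delta$ is large, it must vanish. Write $j/d=u/s$ and $j'/d'=u'/s'$ in lowest terms. Because $(\ell_1,\ell_2)=(\ell_1',\ell_2')=1$, the two points have orders $s$ and $s'$ in $(\R/\Z)^2$. Hence $s=s'$, and
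\[
u\ell_1\equiv u'\ell_1',\qquad u\ell_2\equiv u'\ell_2'\pmod s.
\]
These congruences determine $u'$ modulo $s$ from $u,\bl,\bl'$, and they imply $\ell_1\ell_2'\equiv\ell_2\ell_1' \bmod s$. As $s\le8L$, a choice of $\ell_2,\ell_1'$ leaves $O(L^2/s)$ values for $\ell_1\ell_2'$, and each value has at most two factorizations into two primes. So there are $O(L^4/s)$ choices for $\bl,\bl'$. There are at most $s$ choices for $u$, and both $d$ and $d'$ are multiples of $s$. The sum in \eqref{tbound} is therefore
\[
\ll\sum_{E<s\le8L}\frac{L^4}s\cdot s\cdot\Big(\frac{\log q}s\Big)^2\ll q^\epsilon L^4\Delta^{-4}.
\]
By \eqref{params} we also have $qL^6=N^2L^4\Delta^{-4}$. Inserting these bounds into \eqref{s2t} gives
\begin{align}
\label{s2} S_2\ll q^\epsilon L^2N^2\Delta^{-2}.
\end{align}

\subsection{Removing the divisibility condition (small denominators)}
For $s\mid d$, the fractions $j/d$ with denominator $s$ produce the Ramanujan sum $c_s(k)$. Replacing $d$ by $sd$, we have
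\[
S_3\le\sum_{\ell_1\ne\ell_2}\sum_{s\le E}\frac1s\sum_{m_1,m_2\sim N}|c_s(k)|\,\Big|\sum_{D/s<d\le8L/s}\frac1dw\Big(\frac k{sdN}\Big)F_{\bl,sd}\Big(\frac{m_1}{m_2}\Big)\Big|.
\]
Only $k>0$ contributes. For $u>0$ we may write $w(u)=\intt\widetilde w(t)u^{-it}\,dt$ with $\widetilde w$ a Schwartz function. The innermost sum is then at most $\intt|\widetilde w(t)Z(m_1/m_2)|\,dt$ in absolute value, where
\[
Z(x)=Z_{\bl,s,t}(x)=\sum_{D/s<d\le8L/s}d^{-1+it}F_{\bl,sd}(x)\ll\log q.
\]
Next we use
\[
|c_s(k)|\le\sum_{r\mid(s,k)}r=\sum_{r\mid s}\ \sum_{j \bmod r}e\Big(\frac{jk}r\Big).
\]
The right hand side is non-negative, so we may insert the majorant $\Phi$ and apply \eqref{equi} with $\Psi=|Z|$ and $\xi=\frac jr(\ell_1,-\ell_2)$. If $j\not\equiv0 \bmod r$, then $\|\xi\|\ge1/E>1/N$ and $W(\xi)=0$. Thus
\[
\sum_{m_1,m_2\sim N}|c_s(k)|\,\Big|Z\Big(\frac{m_1}{m_2}\Big)\Big|\ll q^\epsilon\Big(H\sum_{x\in\F_q}|Z(x)|+Eq\Big).
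\]
Here $Eq=N^2\Delta^{-46}$. We apply Cauchy--Schwarz in $\bl$ and $x$, and add the terms $\ell_1=\ell_2$ by positivity, to get
\begin{align}
\label{s3y} S_3\ll q^\epsilon L^2N^2\Big(\Delta^{-46}+\sup_{s\le E,\ t\in\R}Y_{s,t}^{\half}\Big),\qquad Y_{s,t}=\frac1{L^2q}\sum_{\bl\in\mathcal L^2}\sum_{x\in\F_q}|Z_{\bl,s,t}(x)|^2.
\end{align}

\subsection{Averaging over the amplifier (Jacobi sums)}\label{jacobi}
The substitution $z=\ell_2/(\ell_1x-\ell_2)$ maps the $x$ with $\ell_1x\ne\ell_2$ bijectively onto $\F_q^\times$, and
\[
F_{\bl,sd}(x)=f\Big(\frac{sd(z+1)}{\ell_1}\Big)\overline f\Big(\frac{sdz}{\ell_2}\Big).
\]
The right hand side vanishes at $z=0$. Opening the square in $Y_{s,t}$, we therefore get
\begin{align}
\label{yg} Y_{s,t}\le\sum_{D/s<d,d'\le8L/s}\frac1{dd'}\Big|\frac1q\sum_{z\in\F_q}G(z+1)\overline{G(z)}\Big|,
\end{align}
where, for given $s,d,d'$, we have put
\[
g(y)=f(sdy)\overline f(sd'y),\qquad G(z)=\frac1L\sum_{\ell\in\mathcal L}g\Big(\frac z\ell\Big).
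\]
Note that $\|g\|_2\ll1$ and $\widehat g(\chi_0)=C_f(d/d')$. Also
\[
G=\sum_\chi\widehat g(\chi)P(\overline\chi)\chi,\qquad P(\chi)=\frac1L\sum_{\ell\in\mathcal L}\chi(\ell)\ll1.
\]
Write $G=G_1+G_2$, where $G_1$ consists of the terms with $|P(\overline\chi)|>L^{-1/5}$. Then $\|G_1\|_2\ll1$ and $\|G_2\|_2\ll L^{-1/5}$. By Cauchy--Schwarz, replacing $G$ by $G_1$ changes the average over $z$ in \eqref{yg} by $O(L^{-1/5})$.

Unless $\chi=\psi=\chi_0$, the Jacobi sum $\sum_z\chi(z+1)\overline\psi(z)$ has absolute value at most $q^\half$. Hence
\begin{align*}
\frac1q\sum_zG_1(z+1)\overline{G_1(z)}&\ll|\widehat g(\chi_0)|^2+q^{-\half}\Big(\sum_{|P(\overline\chi)|>L^{-1/5}}|\widehat g(\chi)P(\overline\chi)|\Big)^2\\
&\ll|C_f(d/d')|^2+q^{-\frac1{10}+\epsilon},
\end{align*}
by Cauchy--Schwarz and \eqref{short} with $v=\frac15$. Both $L^{-1/5}$ and $q^{-1/10}$ are at most $\Delta^{-4}$, and $D/s\ge\Delta^{17}$. We conclude that
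\[
Y_{s,t}\ll\mathcal Q(f)+q^\epsilon\Delta^{-4}.
\]
Together with \eqref{stos1}, \eqref{s2} and \eqref{s3y}, this shows that $S\ll q^\epsilon L^2N^2(\Delta^{-2}+\mathcal Q(f)^\half)$. Now \eqref{goal} follows from \eqref{btos}.

\subsection{Averaging over the dilations}
By \eqref{fprops} and Cauchy--Schwarz, we have $C_f(r)=C_h(r)+O(q^\epsilon H^{-\half})$ for every $r$. So
\begin{align}
\label{qfh} \mathcal Q(f)\ll\mathcal Q(h)+q^\epsilon H^{-1}.
\end{align}
The expansion \eqref{corr} gives
\[
\mathcal Q(h)=\sum_{\chi,\psi}|\widehat h(\chi)|^2|\widehat h(\psi)|^2\Big|\sum_{\Delta^{17}<d\le8L}\frac{\chi\overline\psi(d)}d\Big|^2.
\]
Split the sum over $d$ into $O(\log q)$ pieces $P_U(\chi\overline\psi)$, each supported on $d\sim U$ for some $U\ge\Delta^{17}$, and separate the pieces by Cauchy--Schwarz. For each $U$, the pairs $\chi,\psi$ with $|P_U(\chi\overline\psi)|\le U^{-1/17}$ contribute at most $\Delta^{-2}M^2$, by \eqref{hprops}. For the other pairs we use $|\widehat h(\chi)|^2\le N^{-4/17}$, sum over $\chi$ by \eqref{short} with $v=\frac1{17}$, and then sum over $\psi$. They contribute
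\[
\ll q^{\frac2{17}+\epsilon}N^{-\frac4{17}}M=q^\epsilon H^{-\frac2{17}}M\ll q^\epsilon\Delta^{-4}.
\]
Thus $\mathcal Q(h)\ll q^\epsilon(\Delta^{-2}M^2+\Delta^{-4})$. Combining this with \eqref{mtob}, \eqref{goal} and \eqref{qfh}, we arrive at
\[
M\ll q^\epsilon\big(\Delta^{-1}+\Delta^{-\half}M^\half\big).
\]
It follows that $M\ll q^\epsilon\Delta^{-1}$, which completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{density}}

\subsection{Set up}
In this section implied constants may depend on $\mathfrak f,T,\sigma$ and on a small fixed $\delta>0$. Put
\[
X=q^\delta,\qquad Y=q^y,\qquad y=\frac{49}{148-100\sigma}.
\]
Then $\half<y<1$, and a calculation shows that $\kappa=1-y(2\sigma-1)$ and
\begin{align}
\label{balance} qY^{1-2\sigma}=Y^{4-4\sigma}\Big(\frac q{Y^2}\Big)^{\frac1{50}}=q^\kappa.
\end{align}
Since $y<1$ and $y(2-\sigma)\le1$, we also have
\begin{align}
\label{room} q^{2-2\sigma}\le q^\kappa,\qquad Y^{3-3\sigma}\le q^\kappa.
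\end{align}
For $\chi\ne\chi_0$, the function $L(s,\mathfrak f\otimes\chi)$ is entire and has conductor $\asymp q^2$. It has $O(\log q)$ zeros with $\beta\ge\sigma$ and $|\gamma|\le T$ \cite[Theorem 5.8]{iwakow}. So it is enough to count the characters for which there is at least one such zero $\rho=\beta+i\gamma$.

\subsection{Detecting a zero}
We follow the classical method \cite[Chapter 12]{mon}. Let $M_X(s,\chi)$ be the Dirichlet series of $1/L(s,\mathfrak f\otimes\chi)$ truncated to $n\le X$. Then
\[
L(s,\mathfrak f\otimes\chi)M_X(s,\chi)=1+\sum_{n>X}\frac{c_n\chi(n)}{n^s},
\]
where $c_n$ does not depend on $\chi$. By Deligne's bound, $c_n\ll n^\epsilon$ and $M_X(\half+it,\chi)\ll X$. Mellin inversion and a shift of contour give
\[
e^{-1/Y}+\sum_{n>X}\frac{c_n\chi(n)}{n^\rho}e^{-n/Y}=\frac1{2\pi i}\int\limits_{(\half-\beta)}L(\rho+z,\mathfrak f\otimes\chi)M_X(\rho+z,\chi)Y^z\Gamma(z)\,dz,
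\]
because the zero at $\rho$ cancels the pole at $z=0$. The terms with $n>Y(\log q)^2$ are negligible. Hence either
\begin{align}
\label{class2} \intt|L(\thalf+it,\mathfrak f\otimes\chi)|e^{-|t|}\,dt\gg\frac{Y^{\sigma-\half}}X,
\end{align}
or, for one of the $O(\log q)$ numbers $N=2^jX\le Y(\log q)^2$ with $j\ge 0$,
\begin{align}
\label{class1} \Big|\sum_{n\sim N}\frac{c_n\chi(n)}{n^\rho}e^{-n/Y}\Big|\gg\frac1{\log q}.
\end{align}

The approximate functional equation \cite[Theorem 5.3]{iwakow} and \eqref{mvt} give
\[
\sum_{\chi\ne\chi_0}|L(\thalf+it,\mathfrak f\otimes\chi)|^2\ll(q(1+|t|))^{1+\epsilon}.
\]
So the number of characters satisfying \eqref{class2} is $O(q^{1+\epsilon}X^2Y^{1-2\sigma})=O(q^{\kappa+2\delta+\epsilon})$.

\subsection{Applying the large value estimate}
Fix $N$, and let $\mathcal R$ be the set of characters for which \eqref{class1} holds at some zero under consideration. By Mellin inversion of $w(u)u^{-\rho}$, we have $u^{-\rho}=\intt J_\rho(t)u^{-it}\,dt$ for $1\le u\le2$, with $J_\rho(t)\ll(1+|t|)^{-2}$ uniformly in $\rho$. Taking $u=n/N$, we see that every $\chi\in\mathcal R$ satisfies
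\[
\intt\Big|\sum_{n\sim N}c_ne^{-n/Y}n^{-it}\chi(n)\Big|\frac{dt}{(1+|t|)^2}\gg\frac{N^\sigma}{\log q}.
\]
We sum over $\mathcal R$, choose a suitable $t$, and normalize the coefficients. This gives a single sum $A(\chi)$ of the form \eqref{adef} with
\begin{align}
\label{l1} \sum_{\chi\in\mathcal R}|A(\chi)|\gg|\mathcal R|N^\sigma q^{-\epsilon}.
\end{align}

Suppose first that $N\ge q^\half$. By H\"older's inequality and Theorem \ref{main}, the left hand side of \eqref{l1} is
\[
\ll|\mathcal R|^\half N+|\mathcal R|^{\frac34}N^{1+\epsilon}\Big(\frac q{N^2}\Big)^{\frac1{200}}.
\]
Therefore
\[
|\mathcal R|\ll q^\epsilon\Big(N^{2-2\sigma}+N^{4-4\sigma}\Big(\frac q{N^2}\Big)^{\frac1{50}}\Big).
\]
Both terms increase with $N$, and $N\le Y(\log q)^2\le q$. By \eqref{balance} and \eqref{room}, we get $|\mathcal R|\ll q^{\kappa+\epsilon}$.

Now suppose that $N<q^\half$. Let $k$ be the least integer with $N^k\ge Y$, so that $2\le k\ll1$. H\"older's inequality and \eqref{mvt}, applied to $A(\chi)^k$, give
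\[
|\mathcal R|\ll q^\epsilon\big(qN^{k(1-2\sigma)}+N^{k(2-2\sigma)}\big).
\]
The first term in the bracket is at most $qY^{1-2\sigma}=q^\kappa$. If $k=2$ then $N^k<q$, while if $k\ge3$ then $N^k<Y^{\frac k{k-1}}\le Y^{\frac32}$. In either case the second term is at most $q^\kappa$, by \eqref{room}. Summing over $N$ and taking $\delta$ small proves Theorem \ref{density}.

\section{Proofs of the corollaries}

\subsection{Corollary \ref{bilinear}}
Let $A(\chi)$ and $B(\chi)$ be the sums \eqref{adef} with coefficients $a_n$ and $b_n$. The bilinear form equals $\sum_\chi\widehat K(\chi)A(\chi)B(\chi)$. The characters for which $|A(\chi)|$ and $|B(\chi)|$ both exceed $N^{16/17}$ contribute $O(N^2\max|\widehat K(\chi)|)$, by \eqref{top} and Cauchy--Schwarz. Over the other characters we have
\[
\sum|A(\chi)B(\chi)|^2\ll N^{2+\frac{32}{17}}+N^{4+\epsilon}\Big(\frac q{N^2}\Big)^{\frac1{50}}\ll N^{4+\epsilon}\Big(\frac q{N^2}\Big)^{\frac1{50}},
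\]
using \eqref{top} when exactly one factor exceeds $N^{16/17}$, and \eqref{thmline} when neither does. Since $\sum_\chi|\widehat K(\chi)|^2\le1$, the result follows from Cauchy--Schwarz.

\subsection{Corollary \ref{primes}}
Take $A(\chi)=\sum_{p\in\mathcal P}\chi(p)$, so that $A(\chi_0)=|\mathcal P|\asymp N/\log N$. Theorem \ref{main} and \eqref{hyp} give
\[
\sum_{\chi\ne\chi_0}|A(\chi)|^4\ll\frac{N^4}{(\log N)^6}+N^{4+\epsilon}q^{-\frac\delta{25}}\ll\frac{|\mathcal P|^4}{(\log N)^2}.
\]
The number of representations of $a$ as $p_1p_2p_3p_4$ is $\frac1{q-1}\sum_\chi\overline\chi(a)A(\chi)^4$, which proves the first assertion. If $r_2(a)$ is the number of representations as $p_1p_2$, then
\[
\sum_{a\in\F_q^\times}\Big|r_2(a)-\frac{|\mathcal P|^2}{q-1}\Big|^2=\frac1{q-1}\sum_{\chi\ne\chi_0}|A(\chi)|^4\ll\frac{|\mathcal P|^4}{q(\log N)^2},
\]
and the second assertion follows from Chebyshev's inequality.

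Finally, $A(\chi)^4$ has length $O(N^4)$, and the squares of its coefficients sum to $O(|\mathcal P|^4)$. The large sieve \cite[Theorem 7.13]{iwakow} gives
\[
\sum_{\substack{q\le N^2\\ q\text{ prime}}}\ \sum_{\substack{\chi \bmod q\\ \chi\ne\chi_0}}|A(\chi)|^8\ll N^4|\mathcal P|^4\ll\frac{N^8}{(\log N)^4}.
\]
Each prime for which \eqref{hyp} fails contributes at least $N^8(\log N)^{-24}$ to the left hand side, so there are $O((\log N)^{20})$ of them.

\end{document}
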